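\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{fact}{Fact}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\bB}{\mathbf B}
\newcommand{\bT}{\mathbf T}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\title{Indecomposable Higher Chow Cycles on Calabi--Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth hypersurface $X$ of degree $n+2$ in $\PP^{n+1}$ carries a holomorphic
$n$-form, so by Mumford's theorem its zero-cycles are not supported on a
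divisor. We prove the analogous statement for $K_1$. If $n\ge 3$ and $X$ lies in
a certain nonempty Zariski open set defined over $\Q$, then
$CH^n_{\ind}(X,1)$ is uncountable, even modulo the cycles supported on any given
divisor. The first case is the general quintic threefold. The cycles come from
pairs of constant cycle divisors. They are invisible to the regulator, and we
detect them by the Frobenius slopes of a $p$-adic volume.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$. An element of
$CH^n(X,1)$ is represented by a sum $\sum C_i\otimes f_i$ of curves
$C_i\subset X$ with rational functions $f_i$ whose divisors cancel on $X$. It is
decomposable if the $f_i$ can be taken constant. All Chow groups in this paper
have rational coefficients, and we put
\[
CH^n_{\ind}(X,1):=CH^n(X,1)\big/\,\mathrm{Im}\big(\C^*\otimes CH^{n-1}(X)\big).
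\]
For a closed subset $Y\subset X$ we also consider
\[
I(X,Y):=CH^n_{\ind}(X,1)\big/\{\text{classes supported on }Y\}.
\]

A nonzero holomorphic $n$-form prevents $CH_0(X)$ from being supported on a
divisor \cite{Mu}, \cite{V4}. Lewis \cite{Le} found a counterpart of this
theorem for higher cycles, under a hypothesis on the real regulator of a family
of cycles. The hypothesis was verified by Gordon and Lewis \cite{GL} for general
products of three elliptic curves and by Collino \cite{Co} for general
hyperelliptic Jacobians of genus $3$. Further uncountable groups were found in
\cite{CF} and \cite{RS}. All these examples are abelian varieties or products.

Less is known for hypersurfaces in $\PP^{n+1}$. In degree at most $n+1$ the
group $CH^n_{\ind}(X,1)$ vanishes, by the decomposition of the diagonal
\cite{BS}. In large degree Nori's connectivity theorem kills its Hodge-theoretic
invariants on the very general member \cite{MS}, \cite{V1}. In between, Voisin
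\cite{V1} constructed a nonzero class on the very general hypersurface of degree
$2n$, and Chen and Lewis \cite{CL} proved that the real regulator of a general
quartic surface is surjective.

We prove the full analogue of Mumford's theorem in degree $n+2$. \emph{For each
$n\ge3$ there is a nonempty Zariski open set of hypersurfaces $X$ of degree $n+2$,
defined over $\Q$, for which $I(X,Y)$ is uncountable whenever $Y\neq X$}
(Theorem \ref{main}). Thus the level of $CH^n_{\ind}(X,1)$ in the sense of Lewis
is $n-1$, the largest possible value; his condition could give at most $n-2$
here. The hypersurface need not be very general. For instance the theorem holds
for all quintic threefolds with rational coefficients outside one proper
subvariety. Voisin has conjectured that $CH^2_{\ind}$ is always countable, so the
restriction $n\ge3$ should be necessary; we prove nothing about that conjecture.

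Our cycles are attached to two divisors on $X$ all of whose points are
rationally equivalent to a point $x$. A point of their intersection is
equivalent to $x$ for two different reasons, and the difference of the two
reasons is a higher cycle. Collino's basic cycle arises in a similar way, from
two curves through the same two Weierstrass points. Such constant cycle
subvarieties are studied in \cite{Huy}, \cite{V3}, \cite{Ba}, and they can be
moved by Voisin's $K$-correspondences \cite{V2}, \cite{V3}. We show that the
moved divisors are so numerous that, on a small $p$-adic polydisc, two of them
can be made to meet along a lifting of a Fermat hypersurface. The volume between
the two divisors is a cohomology class on that hypersurface. It has a component
of Frobenius slope strictly between $0$ and $1$, which neither a decomposable
family nor a family supported on $Y$ can produce.

Our invariant is akin to Besser's $p$-adic Abel--Jacobi map \cite{Be}. The use
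of slopes $<1$ to discard what lives on divisors follows Esnault \cite{Es}. The
passage from a group of algebraic transformations to a $p$-adic Lie group is
Skolem's method, as used for instance in \cite{CX}.

Section 1 gives the condition which replaces that of Lewis. Section 2 proves a
theorem valid for any variety with a holomorphic $n$-form, and in the last
section we check its hypotheses for hypersurfaces.

\section{A $p$-adic condition for indecomposability}

In this section $X$ is smooth, projective and connected of dimension $n\ge3$,
and $\Omega$ is a holomorphic $n$-form on $X$. We fix a prime $p$ and an
isomorphism $\C\simeq\C_p$.

\subsection{Motives, slopes and some definitions}

We work in Voevodsky's category of geometric motives over $\C$ with rational
coefficients \cite{Vo}, \cite{MVW}. For $S$ smooth one has
\[
\Hom\big(M(S)(j)[2j+m],\,M(X)\big)=CH^{n-j}(S\times X,m).
\]
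A class supported on $S\times Y$ gives a morphism which factors through $M(Y)$.
The product of a unit on $S$ with a class $Z\in CH^{n-1}(S\times X)$ is a
composite
\[
M(S)[1]\longrightarrow M(S)(1)[2]\xrightarrow{\ Z\ }M(X).
\]

We write $H^i(M)$ for de Rham cohomology. The Hodge filtration extends to
motives \cite{Hu}, and $F^nH^*$ is again a cohomological functor. On a diagram
of smooth varieties it is computed by logarithmic forms of degree $\ge n$.

\begin{definition}
A motive $M$ is \emph{small} if $F^nH^*(M)=0$.
\end{definition}

The motive of any variety of dimension $<n$ is small, and so is $M(S)(1)$ when
$\dim S\le n-2$. Shifts and cones of small motives are small.

De Rham cohomology extends to rigid analytic motives over $\C_p$, where it is
computed by overconvergent forms on dagger spaces \cite{Ve}. The compact rigid
motives include the analytifications of geometric motives and the motives of
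finite diagrams of smooth dagger affinoids. We use the Hyodo--Kato isomorphism
in the following form, due to Binda, Gallauer and Vezzani \cite{BGV}; for dagger
spaces see also \cite{CN}.

\begin{fact}
For a compact rigid motive $M$ over $\C_p$, the space $H^i(M)$ is, naturally in
$M$, the scalar extension of a finite-dimensional $\varphi$-module over
$W(\overline{\mathbb F}_p)[1/p]$. This realization is monoidal and agrees with
Hyodo--Kato cohomology. On the generic fibre of a smooth formal scheme it is the
rigid cohomology of the special fibre.
\end{fact}

By the Dieudonn\'e--Manin theorem we obtain a finite decomposition by slopes
\[
H^i(M)=\bigoplus_{s\in\Q}H^i(M)_s ,
\]
which is respected by all morphisms, algebraic or analytic. Each $H^*(-)_s$ is a
cohomological functor. The slopes of a smooth variety are $\ge0$, and passing
from $M$ to $M(1)$ raises all slopes by $1$.

\begin{lemma}\label{birational}
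Let $s<1$ and let $S'\to S$ be a dominant morphism of smooth irreducible
varieties of the same dimension. Then $H^*(S)_s\to H^*(S')_s$ is injective. It is
bijective if $S'$ is open in $S$.
\end{lemma}

\begin{proof}
If $S'$ is open, the Gysin triangles show that the cone of $M(S')\to M(S)$ is an
iterated extension of motives $M(Z)(c)[2c]$ with $Z$ smooth and $c\ge1$. Their
slopes are $\ge1$. In general we may therefore shrink until $S'\to S$ is finite
\'etale, and use the trace.
\end{proof}

\subsection{The slope regulator}

Fix a rational number $s$ with $0<s<1$ which is not a slope of $H^*(X)$. Let
$u:M\to M(X)$ be a morphism with $M$ small, and let $C$ be a cone of $u$. The
exact sequence
\[
H^{n-1}(X)\to H^{n-1}(M)\to H^n(C)\to H^n(X)\to H^n(M)
\]
gives isomorphisms
\[
F^nH^n(C)\simeq F^nH^n(X),\qquad H^{n-1}(M)_s\simeq H^n(C)_s .
\]
Let $\widetilde\Omega\in F^nH^n(C)$ be the lifting of $\Omega$.

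\begin{definition}
The \emph{slope regulator} $r_s(u)\in H^{n-1}(M)_s$ is the component of slope
$s$ of $\widetilde\Omega$.
\end{definition}

Let $v:M'\to M$ be a morphism of small motives. Completing $(v,\mathrm{id})$ to a
morphism of triangles we see that
\begin{equation}\label{functorial}
r_s(u\circ v)=v^*r_s(u).
\end{equation}
The case $v=\mathrm{id}$ shows that $r_s(u)$ does not depend on the cone.
Applying \eqref{functorial} to the two inclusions and the diagonal
$M\to M\oplus M$ shows that $r_s$ is additive in $u$. Finally $r_s(u)=0$ if $u$
factors through a small motive which does not have $s$ as a slope.

\subsection{The condition}

Let $T$ be smooth and irreducible of dimension $n-2$, not necessarily complete.
A class $\xi\in CH^n(T\times X,1)$ is a morphism $M(T)[1]\to M(X)$, so it has a
slope regulator $r_s(\xi)\in H^{n-2}(T)_s$. We write $\xi_t\in CH^n(X,1)$ for its
value at $t\in T(\C)$.

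\begin{proposition}\label{condition}
Let $Y\subsetneq X$ be closed, and assume that $s\in(0,1)$ is a slope neither of
$H^*(X)$ nor of $H^*(Y)$. If $r_s(\xi)\neq0$, then the $\xi_t$ have uncountably
many different images in $I(X,Y)$.
\end{proposition}

\begin{proof}
Suppose that these images are represented by countably many classes
$\zeta_i\in CH^n(X,1)$. Let $k_0\subset\C$ be a countable algebraically closed
field over which $X$, $Y$, $T$, $\xi$ and the $\zeta_i$ are defined, and let $t$
be a $k_0$-generic point of $T$. For some $i$ we have
\[
\xi_t=\zeta_i+\eta+\sum_j c_j\cdot Z_j ,
\]
with $\eta$ supported on $Y$, $c_j\in\C^*$ and $Z_j\in CH^{n-1}(X)$. This
relation holds over a finitely generated extension of $k_0(T)$. Hence it spreads
out over a smooth $k_0$-variety $T'$ dominating $T$, on which the $c_j$ are
units. After restriction to a suitable smooth subvariety we may assume that $T'$
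is irreducible of dimension $n-2$ and still dominates $T$.

Extend scalars to $\C$. The pull-back of $\xi$ to $T'$ is a sum of morphisms
which factor through $\Q[1]$, through $M(Y)$, or through $M(T')(1)[2]$. These
three motives are small and do not have $s$ as a slope. So $r_s(\xi)$ vanishes
on $T'$, and by Lemma \ref{birational} it vanishes on $T$.
\end{proof}

\section{The basic construction}

We keep $X$ and $\Omega$, and we fix a point $x\in X$ at which $\Omega$ does not
vanish.

\subsection{Two constant cycle divisors}

By a \emph{configuration} we mean a commutative square of smooth irreducible
varieties
\[
\begin{CD}
T @>{j'}>> D'\\
@V{j''}VV @VV{\phi'}V\\
D'' @>{\phi''}>> X
\end{CD}
\]
with $\dim T=n-2$ and $\dim D'=\dim D''=n-1$, such that every point of
$\phi'(D')$ and of $\phi''(D'')$ has class $[x]$ in $CH_0(X)$.

Let $M$ be the motive of the complex $T\to D'\sqcup D''$ with differential
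$j'-j''$. It is small. The maps $\phi',\phi''$ define $u:M\to M(X)$, whose cone
$C$ is the total complex of the square. An $n$-form vanishes on $D'$ and on
$D''$, so $\widetilde\Omega\in F^nH^n(C)$ is the class of the cocycle
$(\Omega,0,0)$. Let $p$ and $s$ be as in 1.2.

\begin{proposition}\label{cycle}
If $\widetilde\Omega$ has a nonzero component of slope $s$, then there are a dense
open set $T^\circ\subset T$ and a class $\xi\in CH^n(T^\circ\times X,1)$ with
$r_s(\xi)\neq0$.
\end{proposition}

\begin{proof}
The graph of $\phi'$ and the cycle $D'\times x$ have the same class over the
generic point of $D'$ \cite{BS}. Now $S\mapsto CH^n(S\times X)$ is a homotopy
invariant presheaf with transfers. For such a presheaf, restriction from a local
ring of a smooth variety to the function field is injective
\cite[Theorem 11.3]{MVW}. So the two classes agree over a Zariski neighbourhood
of any given point of $D'$. The same is true for $D''$.

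Choose $t_0\in T$, replace $D'$ and $D''$ by such neighbourhoods of $j'(t_0)$ and
$j''(t_0)$, and replace $T$ by the intersection $T^\circ$ of their preimages. By
Lemma \ref{birational} this does not change $H^n(C)_s$, so we still have
$r_s(u)\neq0$.

Let $u_0:M\to\Q\to M(X)$ be defined by the constant maps to $x$. Then $u-u_0$
vanishes on $M(D')\oplus M(D'')$. Hence $u-u_0=\xi\circ\partial$ for some $\xi$,
where $\partial:M\to M(T^\circ)[1]$ is the boundary. Since $r_s(u_0)=0$ we get
$\partial^*r_s(\xi)=r_s(u)\neq0$.
\end{proof}

\subsection{Dilations}

Consider a pointed variety $(U,o)$ with two \'etale maps $a,b:(U,o)\to(X,x)$,
and suppose that for some $\mu\in\Q^*$
\[
[b(z)]-[x]=\mu\,\big([a(z)]-[x]\big)\quad\text{in }CH_0(X),\qquad z\in U.
\]
We then say that the germ $\sigma=b\circ a^{-1}$ at $x$ has \emph{multiplier}
$\mu$. Such germs form a group: one composes them by fibre products and inverts
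them by exchanging $a$ and $b$. By Mumford's theorem
\cite[Proposition 10.24]{V4} we have $\sigma^*\Omega=\mu\,\Omega$. In particular
$\det d\sigma(x)=\mu$.

\begin{definition}
The germ $\sigma$ is a \emph{dilation} if $\mu\neq\pm1$ and the locus
$\Delta=\{a=b\}$ is a smooth hypersurface near $o$.
\end{definition}

For $z\in\Delta$ we have $(\mu-1)([a(z)]-[x])=0$, so all points of $a(\Delta)$
have class $[x]$. We regard the germ of $\Delta$ at $o$ as a germ of hypersurface
in $X$. Since $\sigma$ fixes it pointwise,
\[
d\sigma(x)=1+(\mu-1)\,e\otimes\ell,\qquad
e\in T_xX,\quad \ell\in T^*_xX,\quad \ell(e)=1,\quad \ker\ell=T_x\Delta .
\]

\begin{theorem}\label{criterion}
Let $X$ be smooth and projective of dimension $n\ge3$, with a holomorphic
$n$-form which does not vanish at $x$. Suppose that there are dilations
$\sigma_1,\dots,\sigma_n$ at $x$ such that
\begin{enumerate}
\item[(a)] the matrix $\big(\ell_i(e_j)\big)$ is invertible and has no zero entry;
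\item[(b)] the function $z\mapsto\tr d(\sigma_1\sigma_2)(z)$ on
$\Delta_1\cap\Delta_2$ has nonzero differential at $x$.
\end{enumerate}
Then $I(X,Y)$ is uncountable for every closed subset $Y\subsetneq X$.
\end{theorem}

The trace in (b) does not depend on coordinates, because $z$ is a fixed point.
The rest of this section is devoted to the proof.

\subsection{The $p$-adic closure of the group}\label{padic}

Choose \'etale coordinates $(w,y)=(w,y_1,\dots,y_{n-1})$ centred at the marked
point of $U_1$, with $\Delta_1=\{w=0\}$. Through $a_1$ they are formal
coordinates on $X$ at $x$, and $\Omega=J\,dw\wedge dy$ with
$dy=dy_1\wedge\dots\wedge dy_{n-1}$.

All our data have models over a finitely generated ring $R\subset\C$, with $X$
and $\Delta_1$ smooth, with the maps $a_i,b_i$ and the coordinates \'etale, and
with $J(0)\in R^*$. By Cassels' theorem \cite{Ca}, $R$ embeds in $\Z_p$ for
infinitely many $p$. We fix such an embedding with $p>n$ and extend it to an
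isomorphism $\C\simeq\C_p$. Then $J$ is a unit of $\Z_p[[w,y]]$, and the
$\sigma_i$ generate a group $\Gamma$ of automorphisms of this ring fixing the
origin.

Let $\Gamma^0\subset\Gamma$ be the subgroup on which $dg(0)\equiv1\bmod p$. For
$g\in\Gamma^0$ the implicit function theorem shows that $g(\Delta_1)$ is a graph
\[
w=\varphi_g(y),\qquad \varphi_g\in\Z_p[[y]],\quad \varphi_g(0)=0 .
\]
This graph is algebraic in the following sense. Write $g$ as a word in the
$\sigma_i^{\pm1}$ and form the corresponding fibre product $(U_g,a_g,b_g)$. Then
$\Delta_g=\Delta_1\times_{a_1,X,a_g}U_g$ is smooth over $\Z_p$. The map $b_g$
sends the residue polydisc of its marked point isomorphically onto the graph of
$\varphi_g$, and it sends every complex point of $\Delta_g$ to a point of class
$[x]$.

\begin{proposition}\label{density}
For every $m\ge1$ there is an integer $k\ge0$ such that each polynomial in
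$p^k\Z_p[y]$ of degree $\le m$ without constant term is a $p$-adic limit of
$m$-jets of series $\varphi_g$, $g\in\Gamma^0$.
\end{proposition}

\begin{proof}
Let $G_m$ be the closure of the image of $\Gamma$ in the group of $m$-jets of
automorphisms over $\Z_p$. It is a compact $p$-adic Lie group. Its Lie algebra
$\mathfrak g_m$ consists of $m$-jets of vector fields vanishing at the origin,
and $\mathfrak g_m\to\mathfrak g_{m-1}$ is surjective. The kernel $\mathfrak k_m$
is a space of vector fields with homogeneous coefficients of degree $m$; here
$\mathfrak k_1=\mathfrak g_1$. We have
$[\mathfrak k_i,\mathfrak k_j]\subset\mathfrak k_{i+j-1}$.

\emph{Linear terms.} Put $\Pi_i=e_i\otimes\ell_i$. The $p$-adic unit $\mu_i$ is not
a root of unity, so the logarithm of a suitable power of $d\sigma_i(x)$ is a
nonzero multiple of $\Pi_i$. Thus $\Pi_i\in\mathfrak k_1$. Moreover
\[
[\Pi_i,\Pi_j]+[\Pi_i,[\Pi_i,\Pi_j]]
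=2\,\Pi_i\Pi_j-2\,\ell_i(e_j)\ell_j(e_i)\,\Pi_i .
\]
So $\mathfrak k_1$ contains all the $\Pi_i\Pi_j=\ell_i(e_j)\,e_i\otimes\ell_j$. By
(a) it is all of $\mathfrak{gl}_n$.

\emph{Quadratic terms.} Suppose that $\mathfrak k_2=0$. Then $\mathfrak g_2$ has
a unique element $E$ whose linear part is the Euler field, and $E$ is invariant
under $G_2$. After a quadratic change of coordinates $E$ is the $2$-jet of the
Euler field itself. A $2$-jet which preserves the Euler field is linear. So
$\sigma_1\sigma_2$ has no quadratic terms in the new coordinates, which
contradicts (b). Hence $\mathfrak k_2\neq0$.

The relation $g^*\Omega=\det dg(0)\cdot\Omega$ holds on $\Gamma$ and passes to
limits. For a $2$-jet $\mathrm{id}+v$ in $G_2$ it says that $v$ has zero
divergence. The quadratic fields of zero divergence form an irreducible
$\mathfrak{gl}_n$-module, so they all lie in $\mathfrak k_2$.

\emph{Higher terms.} We claim that $P(y)\,\partial_w\in\mathfrak k_j$ for every
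homogeneous polynomial $P$ of degree $j\ge1$. This holds for $j=1$. If it holds
for $j$, then, as $n\ge3$, the space $\mathfrak k_{j+1}$ contains
\[
[\,y_2^2\,\partial_{y_1},\ y_1^j\,\partial_w\,]=j\,y_1^{j-1}y_2^2\,\partial_w .
\]
The polynomials of degree $j+1$ in $y$ form an irreducible
$\mathfrak{gl}_{n-1}$-module, so the claim holds for $j+1$.

Finally, the $m$-jet of $\varphi_g$ is an analytic function of $g$ near the
identity of $G_m$. Its differential sends a field $v$ to $v(w)|_{w=0}$. By the
claim this differential is onto the polynomials of degree $\le m$ without
constant term. The image of the function therefore contains a neighbourhood of
$0$, and we conclude because $\Gamma$ is dense in $G_m$.
\end{proof}

\subsection{On the volume between two graphs}

Fix an integer $f\ge2$, and put
\[
q=p^f-1,\qquad h_0=y_1^q+\dots+y_{n-1}^q-1 .
\]
Let $\bB^{j}$ denote the closed unit dagger polydisc of dimension $j$, and let
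$\bT\subset\bB^{n-1}$ be the zero locus of $h_0$. It has smooth, geometrically
irreducible reduction. Let $A$ be the Banach algebra of power series over $\Q_p$
converging for $|y_i|\le p$, with the Gauss norm, and let $\bar A=A/(h_0)$.

Take $h\in A$ with $\|h-h_0\|<1$, and write $h-h_0=\sum_j\epsilon_j$ with
$\epsilon_j$ homogeneous of degree $j$. For $\nu\in\bar A$ of norm $\le1$ we have
\[
h(\nu y)=\nu^q-1+\sum_j\epsilon_j\nu^j\qquad\text{in }\bar A .
\]
Since $q$ is a unit, Hensel's lemma gives a unique root $\nu_h$ with
$\|\nu_h-1\|<1$, and $\nu_h$ depends continuously on $h$. So $y\mapsto\nu_hy$ is
a morphism
\[
\psi_h:\bT\to\bB^{n-1},\qquad h\circ\psi_h=0 .
\]
For $h'\in A$ put
$\eta(h')=\big(\int_0^{y_1}h'\,dy_1\big)\,dy_2\wedge\dots\wedge dy_{n-1}$. This is a
primitive of $h'dy$, convergent for $|y_i|<p$. We define
\[
\pi(h,h'):=\big[\psi_h^*\,\eta(h')\big]\in H^{n-2}(\bT).
\]
The class $\pi(h,h)$ is the $p$-adic counterpart of the volume enclosed by the
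graphs $w=0$ and $w=h(y)$.

\begin{proposition}\label{volume}
The class $\pi(h,h')$ depends continuously on $(h,h')$. There is a polynomial
$h\in\Z_p[y]$ with $\|h-h_0\|<1$ such that $\pi(h,h)$ has a nonzero component of
slope $1/f$.
\end{proposition}

We postpone the proof to \ref{jacobi}.

\subsection{The condition holds: proof of \ref{criterion}}

Let $Y\subsetneq X$ be closed. Choose $f\ge2$ such that $s=1/f$ is a slope neither
of $H^*(X)$ nor of $H^*(Y)$. By Propositions \ref{condition} and \ref{cycle} it
is enough to find a configuration for which $\widetilde\Omega$ has a nonzero
component of slope $s$.

\emph{Choice of the second divisor.} Let $h$ be given by Proposition
\ref{volume}, let $m$ be its degree, and let $k$ be given by Proposition
\ref{density}. As $h\equiv h_0\bmod p$, it has a zero $y^0\in\Z_p^{n-1}$. For a
large integer $r$ put $c=rm+k$. The polynomial $p^c\,h(y^0+p^{-r}y)$ has
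coefficients in $p^k\Z_p$ and no constant term. So we can choose
$g=g_r\in\Gamma^0$ such that the $m$-jet of $\varphi_g$ is as close to it as we
please. Put
\[
h_r(y)=p^{-c}\,\varphi_g\big(p^r(y-y^0)\big).
\]
The terms of degree $j>m$ of $\varphi_g$ have coefficients in $\Z_p$. Their
contribution to $h_r$ has norm at most
\[
p^{\,c-rj+j}=p^{\,k+m-(r-1)(j-m)} .
\]
We can therefore arrange that $h_r\to h$ in $A$ as $r\to\infty$.

Embed $\bB^n$ in the residue polydisc of $x$ by
$\iota(w,y)=(p^cw,\,p^r(y-y^0))$. Up to a nonzero constant,
$\iota^*\Omega=J_r\,dw\wedge dy$ with $J_r=(J\circ\iota)/J(0)$. Put
\[
h'_r(y)=\int_0^{h_r(y)}J_r(w,y)\,dw .
\]
Since $J$ has integral coefficients and $\|h_r\|$ is bounded, $h'_r\to h$ in $A$
as well. By continuity we may fix $r$ so large that $\|h_r-h_0\|<1$ and
$\pi(h_r,h'_r)$ has a nonzero component of slope $s$.

\emph{The configuration.} Write $\psi=\psi_{h_r}$ and consider the square of
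dagger affinoids
\begin{equation}\label{local}
\begin{CD}
\bT @>{\psi}>> \bB^{n-1}\\
@V{\psi}VV @VV{y\mapsto(0,\,y)}V\\
\bB^{n-1} @>{y\mapsto(h_r(y),\,y)}>> \bB^n .
\end{CD}
\end{equation}
Let $D'$ and $D''$ be the components of $\Delta_1$ and $\Delta_g$ over $\C$ which
contain the marked points. They map to $X$ by $a_1$ and $b_g$. By \ref{padic},
the two maps $\bB^{n-1}\to\bB^n\xrightarrow{\iota}X$ lift to $D'$ and to $D''$. We
thus get a map from $\bT$ to $D'\times_XD''$.

Because $h_r\equiv h_0\bmod p$, the differential $dh_r$ does not vanish at any
zero of $h_r$ in $\bB^{n-1}$. So $\bT$ maps to the open part of $D'\times_XD''$
where $D'$ and $D''$ are transversal. This part is smooth of dimension $n-2$. Let
$T$ be its component containing the image of $\bT$. Then $(T,D',D'',X)$ is a
configuration, and \eqref{local} maps to its analytification.

\emph{The computation.} Let $\mathbf C$ be the total complex of \eqref{local}.
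Dagger polydiscs have no de Rham cohomology in positive degree and $n\ge3$, so
\[
H^n(\mathbf C)\simeq H^{n-2}(\bT),
\]
compatibly with slopes. Up to a nonzero constant, the pull-back of
$\widetilde\Omega$ to $\mathbf C$ is the class of $(J_r\,dw\wedge dy,\,0,\,0)$.

The form $J_r\,dw\wedge dy$ has the primitive $\big(\int_0^wJ_r\,dw\big)\,dy$. This
primitive restricts to $0$ on the first graph and to $h'_r\,dy=d\eta(h'_r)$ on the
second. Subtracting two coboundaries, we find that our cocycle is cohomologous
to $\pm(0,\,0,\,\psi^*\eta(h'_r))$. Hence $\widetilde\Omega$ pulls back to a nonzero
multiple of $\pi(h_r,h'_r)$. Pull-back respects slopes, so $\widetilde\Omega$ has
a nonzero component of slope $s$. \qed

\subsection{Jacobi sums and the proof of \ref{volume}}\label{jacobi}

The form $\psi_h^*\eta(h')$ varies continuously in the Banach space of
$(n-2)$-forms on $\{h_0=0,\ |y_i|\le p^{1/2}\}$. The de Rham cohomology of a
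smooth dagger affinoid over $\Q_p$ is finite-dimensional and Hausdorff in the
quotient topology \cite{GK}. This gives the continuity of $\pi$. It also shows
that $H^{n-2}(\bT)$ is spanned by classes of polynomial forms, since these forms
are dense.

\begin{lemma}\label{slope}
The number $1/f$ is a slope of $H^{n-2}(\bT)$.
\end{lemma}

\begin{proof}
The reduction of $\bT$ is an open subset of the Fermat hypersurface of degree $q$
in $\PP^{n-1}$. By the Gysin sequence the two have the same slopes below $1$. By
Weil \cite{We}, the Frobenius eigenvalues over $\mathbb F_{p^f}$ on the primitive
cohomology of the Fermat hypersurface are, up to roots of unity, the numbers
\[
p^{-f}\prod_{i=0}^{n-1}G(\omega^{-a_i}),\qquad 0<a_i<q,\quad
\sum a_i\equiv0\bmod q .
\]
Here $\omega$ is the Teichm\"uller character and $G$ is the Gauss sum. By
Stickelberger's theorem \cite[Proposition 6.13]{Wa}, the valuation of
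$G(\omega^{-a})$ is the sum of the digits of $a$ in base $p$, divided by $p-1$.
Take
\[
a_0=q-p,\qquad a_1=p-n+2,\qquad a_2=\dots=a_{n-1}=1 .
\]
The digits of $a_0$ add up to $f(p-1)-1$, and those of the other $a_i$ add up to
$p$. The eigenvalue has valuation $(f+1)-f=1$, so its slope is $1/f$.
\end{proof}

Choose a polynomial $(n-2)$-form $\theta$ over $\Q_p$ whose class on $\bT$ has a
nonzero component of slope $1/f$, and write $d\theta=P\,dy$. The form
$\eta(P)-\theta$ is closed and of positive degree on affine space, so it is exact.
For small $t\in\Q_p$ let $h=h_0+tP$. Then $\nu_h=1-tP/q+O(t^2)$. If $v$ denotes the
vector field $-(P/q)\sum y_i\partial_{y_i}$, it follows that on $\bT$
\[
\psi_h^*\,\eta(h)=\eta(h_0)+t\,\big(\eta(P)+L_v\,\eta(h_0)\big)+O(t^2).
\]
The Lie derivative $L_v\,\eta(h_0)=h_0\,\iota_v\,dy+d\,\iota_v\,\eta(h_0)$ is exact on
$\bT$, because $h_0$ vanishes there. Therefore
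\[
\pi(h,h)=\pi(h_0,h_0)+t\,[\theta]+O(t^2).
\]
The component of slope $1/f$ is nonzero for all small $t\neq0$. \qed

\section{Higher cycles on the general Calabi--Yau hypersurface}

\subsection{Osculating lines}\label{lines}

From now on $n\ge3$ and $N=n+2$.

\begin{theorem}\label{main}
There is a nonempty Zariski open set, defined over $\Q$, of smooth hypersurfaces
$X\subset\PP^{n+1}_\C$ of degree $n+2$ with the following property. For every
closed subset $Y\subsetneq X$, the quotient of $CH^n_{\ind}(X,1)$ by the classes
supported on $Y$ is uncountable.
\end{theorem}

The dilations will be branches of the correspondence defined by osculating
lines \cite{V2}. Let $X=\{F=0\}$ have degree $N$. Let $U$ be the scheme of pairs
$(z,L)$, where $L\not\subset X$ is a line with contact of order at least $N-1$ at
$z\in X$. Define $a,b:U\to X$ by
\[
a(z,L)=z,\qquad L\cdot X=(N-1)\,z+b(z,L).
\]
Let $x$ be a smooth point of $X$. We call a line $L$ with $L\cdot X=Nx$
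\emph{regular} if $a$ is \'etale at $(x,L)$.

Given a line with $L\cdot X=Nx$, take affine coordinates $z_0,\dots,z_n$ centred
at $x$, with basis vectors $e_0,\dots,e_n$. We may assume that
$F=z_0+(\text{higher terms})$, that $L$ is the axis of $e_i$ for some $i\ge1$,
and that $F(te_i)=t^N$. Near $(x,L)$ the scheme $U$ consists of the pairs
$(z,v)$, with $v_i=1$, such that
\begin{equation}\label{contact}
F(z+tv)=\alpha\,t^{N-1}+\beta\,t^N ,
\end{equation}
and then $b(z,v)=z-(\alpha/\beta)\,v$. Put $A_k(t)=(\partial F/\partial z_k)(te_i)$,
so that $A_i=Nt^{N-1}$. The linearization of \eqref{contact} at $(0,e_i)$ is
\begin{equation}\label{linear}
\sum_{k=0}^n(\dot z_k+t\,\dot v_k)\,A_k(t)=\dot\alpha\,t^{N-1}+\dot\beta\,t^N,
\qquad \dot z_0=\dot v_i=0 .
\end{equation}
Thus $L$ is regular exactly when the $n$ polynomials $A_k$, $k\neq i$, are
linearly independent modulo $t^n$.

Suppose that $L$ is regular. Then \eqref{linear}, read modulo $t^{N-1}$,
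determines $\dot v$ as a linear function of $\dot z\in T_xX$. This function
vanishes at $\dot z=e_i$. Let $\kappa$ be the linear form on polynomials of degree
$\le N$ defined by
\[
\kappa(1)=\kappa(t^N)=0,\qquad \kappa(tA_k)=0\quad(k\neq i),\qquad
\kappa(t^{N-1})=1 .
\]
Applying $\kappa$ to \eqref{linear} gives $d\alpha(e_j)=\kappa(A_j)$, and in
particular $d\alpha(e_i)=N$. So the germ $\sigma_i=b\circ a^{-1}$ has the smooth
fixed hypersurface $\{\alpha=0\}$, and
\[
d\sigma_i(x)=1-N\,e_i\otimes\ell_i,\qquad \ell_i(e_j)=\kappa(A_j)/N .
\]
In particular $b$ is \'etale at $(x,L)$. When $X$ is smooth, all the cycles
$L\cdot X$ have the same class $N[x]$. Hence \emph{a regular line defines a
dilation with multiplier $1-N$}.

\subsection{A point with $n$ regular lines}

Conditions (a) and (b) of Theorem \ref{criterion} only involve germs at $x$, so
they make sense even if $X$ is singular elsewhere. Let $\mathcal A$ be the affine
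space of polynomials $F=z_0+(\text{higher terms})$ of degree $N$ such that
$F(te_i)=t^N$ for all $i=1,\dots,n$.

\begin{proposition}\label{example}
For some $F\in\mathcal A$ the axes of $e_1,\dots,e_n$ are regular and the germs
$\sigma_1,\dots,\sigma_n$ satisfy {\rm(a)} and {\rm(b)}.
\end{proposition}

\begin{proof}
When the first axis is regular, use its $\kappa$ and $\dot v$ to define a
quadratic form on $T_xX$:
\[
Q(\dot z)=\kappa\big(t^{N-2}(\dot z_2+t\,\dot v_2)^2\big).
\]
Let $B$ be the symmetric bilinear form with $B(\dot z,\dot z)=Q(\dot z)$. Note that
$B(\,\cdot\,,e_1)=0$. For the polynomial
\[
z_0+\sum_{j=1}^nz_j^N+\sum_{k=2}^nz_k\,z_1^{k-1}
\]
we have, along the first axis, $A_0=1$ and $A_k=t^{k-1}$ for $k\ge2$. So this axis
is regular, $\kappa$ is the coefficient of $t^{N-1}$, and $\dot v_2=-\dot z_3$.
This gives $Q=-2\dot z_2\dot z_3$. Since $\mathcal A$ is irreducible and symmetric
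in $z_1,\dots,z_n$, we can choose $F\in\mathcal A$ for which all $n$ axes are
regular and $B(e_3,e_2)\neq0$.

\emph{Condition }(a). For distinct $i,j\ge1$ add $c\,z_jz_i^{N-1}$ to $F$. On the
$i$-th axis this adds $c\,t^{N-1}$ to $A_j$, and it changes no other first
derivative on any of the $n$ axes. So regularity, the forms $\kappa$, the
functions $\dot v$ and the form $B$ are unchanged, while $\ell_i(e_j)$ increases
by $c/N$. We can therefore prescribe the off-diagonal entries $\ell_i(e_j)$
arbitrarily. If they all vanish, then $e_3\in\ker\ell_1\cap\ker\ell_2$. We take
them small and nonzero. Then (a) holds, and there is a vector
\[
e\in\ker\ell_1\cap\ker\ell_2\qquad\text{with}\qquad B(e,e_2)\neq0 .
\]

\emph{Condition }(b). Now add $c\,z_1^{N-2}z_2^2$ to $F$, and use $z_1,\dots,z_n$ as
coordinates on $X$. This monomial vanishes to order $2$ along the first axis.
As $N-2\ge3$, it vanishes to order at least $3$ along the others. So it changes
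neither the linear parts of the $\sigma_i$ nor the $2$-jet of $\sigma_2$.

For $i=1$ it adds $c\,t^{N-2}(\dot z_2+t\dot v_2)^2$ to the left side of
\eqref{contact}, modulo terms of order $3$ in $z$. The resulting changes
$\delta v,\delta\alpha,\delta\beta$ are of order $2$, and modulo order $3$ they
satisfy
\[
\sum_{k\neq1}t\,A_k\,\delta v_k+c\,t^{N-2}(\dot z_2+t\dot v_2)^2
=\delta\alpha\,t^{N-1}+\delta\beta\,t^N .
\]
Applying $\kappa$ gives $\delta\alpha=cQ$. So the $2$-jet of $\sigma_1$ changes by
$-cQ\,e_1$. The derivative of $\tr d(\sigma_1\sigma_2)$ in the direction $e$
therefore changes by
\[
-2c\,B\big(e,\ d\sigma_2(x)\,e_1\big)=2cN\,\ell_2(e_1)\,B(e,e_2).
\]
This is a nonzero multiple of $c$, so (b) holds for a suitable $c$.
\end{proof}

\subsection{Deformation and the proof of \ref{main}}

Let $W$ be the set of hypersurfaces of degree $N$ which have a smooth point with
$n$ regular lines satisfying (a) and (b). These are algebraic conditions over
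$\Q$ on the hypersurface, the point and the lines. So $W$ is constructible and
defined over $\Q$.

Let $F$ be as in Proposition \ref{example}, and let $F'$ be any polynomial of
degree $N$ close to $F$ in the classical topology. By regularity and the implicit
function theorem, \eqref{contact} can still be solved near each of the $n$ axes.
This gives functions $\alpha_1,\dots,\alpha_n$ on $\{F'=0\}$ near the origin, which
depend holomorphically on $F'$. For $F'=F$ they vanish at the origin, and their
differentials $N\ell_i$ are independent by (a). So they have a common zero $x'$
near the origin. Through $x'$ pass $n$ lines with contact of order $N$. They are
regular and satisfy (a) and (b), because these conditions are open.

Thus $W$ has nonempty interior in the classical topology. It therefore contains
a nonempty Zariski open set defined over $\Q$. Every smooth member of $W$ has a
nowhere vanishing $n$-form and satisfies the hypotheses of Theorem
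\ref{criterion}. \qed

\begin{remark}
For a smooth hypersurface of dimension $n\ge3$ the space $H^{2n-2}(X,\Q)$ is
spanned by the class of a plane section, and $H^{2n-1}(X,\Q)=0$. So the
decomposable cycles already map onto $H^{2n-1}_{\mathcal D}(X,\Q(n))$, and every
class in Theorem \ref{main} has a representative in the kernel of the regulator.

The members of a family $\xi\in CH^n(S\times X,1)$ with $\dim S\le n-2$ are all
supported on one divisor. Hence finitely many such families never generate
$CH^n_{\ind}(X,1)$ for $X$ as in the theorem. In particular the group of the
general quintic threefold is not generated by a family over a curve.
\end{remark}

The proof needs a point with $n$ regular lines in general position, and we do
not know that every smooth hypersurface has one. Osculating lines exist on every
member, however, and Proposition \ref{density} gives far more than one
configuration. This suggests:

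\begin{conjecture}
The conclusion of Theorem \ref{main} holds for every smooth hypersurface of
degree $n+2$ and dimension $n\ge3$.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{Ba} I. Bazhov, \emph{On the Chow group of zero-cycles of Calabi--Yau
hypersurfaces}, arXiv:1510.05516.

\bibitem{Be} A. Besser, \emph{A generalization of Coleman's $p$-adic integration
theory}, Invent. Math. \textbf{142} (2000).

\bibitem{BGV} F. Binda, M. Gallauer, A. Vezzani, \emph{Motivic monodromy and
$p$-adic cohomology theories}, arXiv:2306.05099.

\bibitem{BS} S. Bloch, V. Srinivas, \emph{Remarks on correspondences and
algebraic cycles}, Amer. J. Math. \textbf{105} (1983).

\bibitem{CX} S. Cantat, J. Xie, \emph{Algebraic actions of discrete groups: the
$p$-adic method}, Acta Math. \textbf{220} (2018).

\bibitem{Ca} J. W. S. Cassels, \emph{An embedding theorem for fields}, Bull.
Austral. Math. Soc. \textbf{14} (1976).

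\bibitem{CL} X. Chen, J. D. Lewis, \emph{The Hodge-$\mathcal D$-conjecture for K3
and abelian surfaces}, J. Algebraic Geom. \textbf{14} (2005).

\bibitem{Co} A. Collino, \emph{Indecomposable higher Chow cycles on low
dimensional Jacobians}, arXiv:math/9909062.

\bibitem{CF} A. Collino, N. Fakhruddin, \emph{Indecomposable higher Chow cycles
on Jacobians}, Math. Z. \textbf{240} (2002).

\bibitem{CN} P. Colmez, W. Nizio{\l}, \emph{On $p$-adic comparison theorems for
rigid analytic varieties, I}, arXiv:1905.04721.

\bibitem{Es} H. Esnault, \emph{Varieties over a finite field with trivial Chow
group of $0$-cycles have a rational point}, Invent. Math. \textbf{151} (2003).

\bibitem{GL} B. B. Gordon, J. D. Lewis, \emph{Indecomposable higher Chow cycles on
products of elliptic curves}, J. Algebraic Geom. \textbf{8} (1999).

\bibitem{GK} E. Gro{\ss}e-Kl\"onne, \emph{De Rham cohomology of rigid spaces},
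Math. Z. \textbf{247} (2004).

\bibitem{Hu} A. Huber, \emph{Realization of Voevodsky's motives}, J. Algebraic
Geom. \textbf{9} (2000); corrigendum, \textbf{13} (2004).

\bibitem{Huy} D. Huybrechts, \emph{Curves and cycles on K3 surfaces}, with an
appendix by C. Voisin, Algebr. Geom. \textbf{1} (2014).

\bibitem{Le} J. D. Lewis, \emph{A note on indecomposable motivic cohomology
classes}, J. Reine Angew. Math. \textbf{485} (1997).

\bibitem{MVW} C. Mazza, V. Voevodsky, C. Weibel, \emph{Lecture notes on motivic
cohomology}, Clay Math. Monographs 2, 2006.

\bibitem{MS} S. M\"uller-Stach, \emph{Constructing indecomposable motivic
cohomology classes on algebraic surfaces}, J. Algebraic Geom. \textbf{6} (1997).

\bibitem{Mu} D. Mumford, \emph{Rational equivalence of $0$-cycles on surfaces},
J. Math. Kyoto Univ. \textbf{9} (1969).

\bibitem{RS} A. Rosenschon, M. Saito, \emph{Cycle map for strictly decomposable
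cycles}, Amer. J. Math. \textbf{125} (2003).

\bibitem{Ve} A. Vezzani, \emph{The Monsky--Washnitzer and the overconvergent
realizations}, arXiv:1509.01718.

\bibitem{Vo} V. Voevodsky, \emph{Triangulated categories of motives over a
field}, in: Cycles, transfers, and motivic homology theories, Ann. of Math.
Studies 143, 2000.

\bibitem{V1} C. Voisin, \emph{Nori's connectivity theorem and higher Chow
groups}, J. Inst. Math. Jussieu \textbf{1} (2002).

\bibitem{V2} C. Voisin, \emph{$K$-correspondences and intrinsic pseudovolume
forms}, arXiv:math/0212110.

\bibitem{V3} C. Voisin, \emph{Chow rings and decomposition theorems for families
of K3 surfaces and Calabi--Yau hypersurfaces}, Geom. Topol. \textbf{16} (2012).

\bibitem{V4} C. Voisin, \emph{Hodge theory and complex algebraic geometry II},
Cambridge University Press, 2003.

\bibitem{Wa} L. C. Washington, \emph{Introduction to cyclotomic fields}, second
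edition, Springer, 1997.

\bibitem{We} A. Weil, \emph{Numbers of solutions of equations in finite fields},
Bull. Amer. Math. Soc. \textbf{55} (1949).

\end{thebibliography}

\end{document}
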